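\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[thm]{Example}
\newtheorem*{problems}{Problems}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[The sharp constant for uniformly Lipschitz mappings]{On the sharp fixed point constant for uniformly Lipschitz mappings in Hilbert spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $C$ be a nonempty bounded closed convex subset of a Hilbert space and $T$ a self-mapping of $C$ all of whose iterates are $k$-Lipschitz. Lifshitz proved in 1975 that $T$ has a fixed point if $k<\sqrt2$, and Baillon found a fixed point free example with $k=\pi/2$. We close this gap by proving that $T$ has a fixed point whenever $k<\pi/2$. The same constant works for left amenable semigroups acting on Hadamard spaces, and it need only bound the quadratic mean of the Lipschitz constants. In that setting an explicit iteration converges geometrically to a H\"older retraction onto the set of common fixed points. The proof rests on a lower bound for the length of a curve which joins two orbits and stays outside a ball.
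\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a nonempty bounded closed convex subset of a Banach space and let $T\colon C\to C$ be continuous. When $C$ is not compact, what can be said about the equation $Tx=x$ depends on how much $T$ expands distances. Lin and Sternfeld \cite{LS} showed that every such $C$ carries a Lipschitz mapping with $\inf_C\|x-Tx\|>0$. Averaging it with the identity brings its Lipschitz constant as close to $1$ as one wishes. Approximation in the weak topology often survives. After the work of Moloney and Weng \cite{MW} in Hilbert spaces, Kalenda \cite{Kal} proved that in a space without copies of $\ell_1$ there is always a sequence $(x_n)$ in $C$ with $x_n-Tx_n\to0$ weakly. Barroso, Kalenda and Lin \cite{BKL} carried this to metrizable locally convex spaces, and contrasted it with the lack of definitive criteria for exact fixed points. For nonexpansive mappings there has since been great progress: recent preprints establish fixed points in all reflexive spaces \cite{OAI}, and on weakly compact convex sets in all renormings of $c_0$ \cite{Bar}.

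This paper concerns the region between these two theories. We ask how much expansion a mapping may have before exact fixed points are lost. By the theorem of Lin and Sternfeld, a bound on $T$ alone is of no use. The appropriate notion, due to Goebel and Kirk \cite{GK73}, bounds all the iterates.

\begin{definition}
A self-mapping $T$ of a metric space is uniformly $k$-Lipschitz if $d(T^nx,T^ny)\le k\,d(x,y)$ for all $x,y$ and all $n\ge1$.
\end{definition}

\begin{rem}
The case $k=1$ is that of nonexpansive mappings. A mapping which is nonexpansive for some equivalent norm, or for some bi-Lipschitz equivalent metric, is uniformly Lipschitz.
\end{rem}

Goebel and Kirk \cite{GK73} proved that in a Hilbert space a uniformly $k$-Lipschitz mapping $T\colon C\to C$ has a fixed point if $k<\sqrt5/2$. Lifshitz \cite{Lif} raised the bound to $\sqrt2$, and Baillon \cite{Bai} gave a fixed point free example with $k=\pi/2$. Locating the threshold in the interval $[\sqrt2,\pi/2]$ is a classical problem; see \cite[Chapter 16]{GK}. The theorem of Lifshitz was later extended to semigroups \cite{DR,IT}, to averaged conditions on the Lipschitz constants \cite{Gor} and to CAT(0) spaces \cite{DKS}, and the fixed point set was shown to be a H\"older retract \cite{Wis}. All these results stop at $\sqrt2$. As far as we know, no fixed point theorem for this class of mappings has gone beyond that number.

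We prove that the threshold is $\pi/2$. The argument compares each point $z$ with the long orbit segments that lie closest to $z$ in quadratic mean, no matter where they start. Join $z$ to the points of such a segment by straight lines and apply the iterates of $T$. Every point of these lines starts a competing orbit, so the resulting curve stays outside a ball centered at $z$. If $z$ were the mean of the segment, the ends of the curve would be orthogonal, and the curve would be at least as long as a quarter circle. For $k<\pi/2$ it is shorter than that. Averaging squared distances along orbits is standard in this subject (see \cite{IT,Gor,Wis}). Lengths of curves outside a ball were used by Koter \cite{Kot} for Lipschitz involutions, and in lower bounds for retractions of the ball onto the sphere \cite[Chapter 21]{GK}. What we add is the minimization over all orbits, which lets these two tools work together.

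The paper is organized as follows. Section 2 gives an elementary proof for a single mapping in a Hilbert space (Theorem \ref{thm:hilbert}). Section 3, which is independent of Section 2, treats left amenable semigroups acting on Hadamard spaces and constructs the retraction (Theorem \ref{thm:hadamard}). In Section 4 we recall Baillon's example, deduce the exact threshold (Corollary \ref{cor:exact}), and show why $\sqrt2$ is a natural barrier for the earlier methods. We end with some problems, among them the corresponding threshold for approximate fixed points, which we do not determine.

\section{On the fixed point property for $k<\pi/2$ in Hilbert spaces}

Hilbert spaces are taken over the reals, which is no restriction. Our first main result is the following.

\begin{thm}\label{thm:hilbert}
Let $C$ be a nonempty bounded closed convex subset of a Hilbert space $H$, and let $T\colon C\to C$ be uniformly $k$-Lipschitz with $0\le k<\pi/2$. Then $T$ has a fixed point.
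\end{thm}

Fix $C$, $T$ and $k$ as in the theorem. For $z\in C$ and $N\ge1$ put
\[
a_N(z)=\inf_{u\in C}\frac1N\sum_{n=1}^N\|T^nu-z\|^2,\qquad
\rho(z)=\sup_{N}a_N(z)^{1/2}.
\]

\begin{lem}\label{lem:rho}
For all $z,w\in C$ the following hold:
\begin{itemize}
\item[(i)] $\lim_N a_N(z)=\rho(z)^2$;
\item[(ii)] $|\rho(z)-\rho(w)|\le\|z-w\|$;
\item[(iii)] $\|z-Tz\|\le(1+k)\rho(z)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Splitting a sum of $N+M$ terms after the $N$-th term, and using $T^Nu\in C$, we obtain $(N+M)a_{N+M}\ge Na_N+Ma_M$. Fekete's lemma applies.

(ii) For fixed $u$ and $N$ the function $z\mapsto(\frac1N\sum_{n\le N}\|T^nu-z\|^2)^{1/2}$ is $1$-Lipschitz by Minkowski's inequality. This property passes to infima and suprema.

(iii) By (i) there are $u_N\in C$ with $\frac1N\sum_{n=1}^N\|T^nu_N-z\|^2\to\rho(z)^2$. For every $n$,
\[
\|z-Tz\|\le\|z-T^{n+1}u_N\|+k\|T^nu_N-z\|.
\]
Take quadratic means over $1\le n\le N$ and let $N\to\infty$. Since $C$ is bounded, the shift of the index does not affect the limit.
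\end{proof}

The constant $\pi/2$ enters through the next lemma.

\begin{lem}\label{lem:curve}
Let $E$ be a Hilbert space and $\Gamma\colon[0,1]\to E$ an $L$-Lipschitz curve with $\|\Gamma(t)\|\ge r>0$ for all $t$. If $L\le\pi r$, then
\[
\langle\Gamma(0),\Gamma(1)\rangle\ge\|\Gamma(0)\|\,\|\Gamma(1)\|\cos(L/r).
\]
\end{lem}

\begin{proof}
For nonzero $x,y\in E$ we have
\[
\Big\|\frac{x}{\|x\|}-\frac{y}{\|y\|}\Big\|^2=\frac{2\|x\|\|y\|-2\langle x,y\rangle}{\|x\|\|y\|}\le\frac{\|x-y\|^2}{\|x\|\|y\|}.
\]
So $\Gamma/\|\Gamma\|$ is an $(L/r)$-Lipschitz curve in the unit sphere. Divide $[0,1]$ into $n$ equal parts. By the triangle inequality for angles, the angle between $\Gamma(0)$ and $\Gamma(1)$ is at most $2n\arcsin\frac{L}{2rn}$, which tends to $L/r$.
\end{proof}

\begin{pro}\label{pro:step}
For every $z\in C$ there is $z'\in C$ with
\[
\|z'-z\|\le\rho(z)\qquad\text{and}\qquad\rho(z')\le\rho(z)\sin k .
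\]
\end{pro}

\begin{proof}
Put $r=\rho(z)$. If $r=0$, take $z'=z$. Otherwise use Lemma \ref{lem:rho}(i) to choose $u_N\in C$ with
\[
R_N^2:=\frac1N\sum_{j=1}^N\|T^ju_N-z\|^2\longrightarrow r^2 .
\]
The means $b_N=\frac1N\sum_{j=1}^NT^ju_N$ lie in $C$, so a subsequence converges weakly to some $z'\in C$. From now on $N$ runs through this subsequence. We have
\[
a_N(z')\le\frac1N\sum_{j=1}^N\|T^ju_N-z'\|^2=R_N^2-2\langle b_N-z,z'-z\rangle+\|z'-z\|^2 ,
\]
and in the limit
\begin{equation}\label{eq:pyth}
\rho(z')^2\le r^2-\|z'-z\|^2 .
\end{equation}
In particular $\|z'-z\|\le r$. In view of \eqref{eq:pyth}, it remains to show that
\begin{equation}\label{eq:far}
\|z'-z\|\ge r\cos k .
\end{equation}

Let $r_M=a_M(z)^{1/2}$. Since $r_M\to r$, we may fix $M$ so large that $r_M>0$ and $kr/r_M<\pi/2$. Let $E_N$ be the Hilbert space of arrays $(x_{nj})$ in $H$, where $1\le n\le M$ and $1\le j\le N$, with inner product $\frac1{MN}\sum_{n,j}\langle x_{nj},y_{nj}\rangle$. As $C$ is convex, we can define a curve in $E_N$ by
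\[
\Gamma_N(t)=\Big(T^n\big((1-t)z+t\,T^ju_N\big)-z\Big)_{n,j},\qquad 0\le t\le1 .
\]
For each fixed $j$, the mean over $n$ of the squared norms of the entries is one of the numbers whose infimum is $a_M(z)$. Therefore $\|\Gamma_N(t)\|\ge r_M$ for all $t$. Every $T^n$ is $k$-Lipschitz, so $\Gamma_N$ is $kR_N$-Lipschitz. The number
\[
A=\|\Gamma_N(0)\|=\Big(\frac1M\sum_{n=1}^M\|T^nz-z\|^2\Big)^{1/2}
\]
is positive and does not depend on $N$. For large $N$ we have $kR_N/r_M<\pi/2$, and Lemma \ref{lem:curve} gives
\begin{equation}\label{eq:lower}
\langle\Gamma_N(0),\Gamma_N(1)\rangle\ge A\,r_M\cos(kR_N/r_M).
\end{equation}
On the other hand,
\[
\langle\Gamma_N(0),\Gamma_N(1)\rangle=\frac1M\sum_{n=1}^M\Big\langle T^nz-z,\ \frac1N\sum_{j=1}^NT^{n+j}u_N-z\Big\rangle .
\]
The inner mean differs from $b_N$ by at most $M\diam(C)/N$ in norm, so it converges weakly to $z'$. Hence
\[
\lim_N\,\langle\Gamma_N(0),\Gamma_N(1)\rangle=\frac1M\sum_{n=1}^M\langle T^nz-z,z'-z\rangle\le A\,\|z'-z\| .
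\]
Comparing with \eqref{eq:lower}, we get $\|z'-z\|\ge r_M\cos(kr/r_M)$. Letting $M\to\infty$ yields \eqref{eq:far}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hilbert}]
Start from any $z_0\in C$ and apply Proposition \ref{pro:step} repeatedly. We obtain points $z_i\in C$ with
\[
\|z_{i+1}-z_i\|\le\rho(z_i)\le(\sin k)^i\rho(z_0).
\]
Since $\sin k<1$, they converge to some $z\in C$. By Lemma \ref{lem:rho}(ii) we have $\rho(z)=0$, and by Lemma \ref{lem:rho}(iii) we have $Tz=z$.
\end{proof}

\section{Amenable semigroups in Hadamard spaces and H\"older retractions}

The proof above uses weak compactness and an inner product, and the point $z'$ need not depend continuously on $z$. In this section we remove all three limitations.

Recall that a Hadamard space is a nonempty complete geodesic metric space $(X,d)$ in which
\begin{equation}\label{eq:CN}
d\big(p,(1-t)x\oplus ty\big)^2\le(1-t)d(p,x)^2+t\,d(p,y)^2-t(1-t)d(x,y)^2 .
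\end{equation}
Here $(1-t)x\oplus ty$ is the point of the geodesic from $x$ to $y$ at distance $t\,d(x,y)$ from $x$; geodesics are unique. Nonempty closed convex subsets of Hilbert spaces are examples. We use the following standard facts (see \cite[Chapters II.1 and II.2]{BH} and \cite{Stu}). The product $X\times\mathbb R$ with the $\ell_2$-metric is a Hadamard space. The nearest point projection onto a nonempty closed convex set is nonexpansive. Finally, for all $x,x',y,y'\in X$ and $t\in[0,1]$,
\begin{gather}
d\big((1-t)x\oplus ty,(1-t)x'\oplus ty'\big)\le(1-t)d(x,x')+t\,d(y,y'),\label{eq:convex}\\
d(x,y')^2+d(x',y)^2-d(x,y)^2-d(x',y')^2\le2\,d(x,x')\,d(y,y').\label{eq:quad}
\end{gather}

Let $S$ be a semigroup. A left invariant mean is a positive linear functional $m$ on $\ell_\infty(S)$ with $m(1)=1$ and $m_sf(us)=m_sf(s)$ for all $u\in S$ and $f\in\ell_\infty(S)$. The subscript indicates the variable being averaged. Such means exist on all commutative semigroups and all solvable groups. We fix $X$, $S$ and $m$.

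We first need barycenters with respect to $m$. The arguments are those used for probability measures in \cite{Stu}. We include them because $m$ is only finitely additive.

\begin{lem}\label{lem:bar}
Let $w=(w_s)_{s\in S}$ be a bounded family in $X$. The function $\varphi_w(x)=m_s\,d(w_s,x)^2$ has a unique minimizer $b(w)$. Moreover:
\begin{itemize}
\item[(i)] $\varphi_w(x)\ge\varphi_w(b(w))+d(x,b(w))^2$ for all $x\in X$;
\item[(ii)] $d(b(w),b(w'))\le m_s\,d(w_s,w'_s)$ for every bounded family $w'$;
\item[(iii)] $\psi(b(w))\le m_s\,\psi(w_s)$ for every continuous convex $\psi\colon X\to\mathbb R$ which is bounded on bounded sets.
\end{itemize}
\end{lem}

\begin{proof}
The function $\varphi_w$ is continuous, and \eqref{eq:CN} gives
\[
\varphi_w((1-t)x\oplus ty)\le(1-t)\varphi_w(x)+t\varphi_w(y)-t(1-t)d(x,y)^2 .
\]
Taking $t=1/2$ shows that every minimizing sequence is Cauchy, so there is a unique minimizer. Taking $y=b(w)$ and letting $t\to1$ gives (i).

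For (ii), write $b=b(w)$ and $b'=b(w')$. By (i) and \eqref{eq:quad},
\begin{align*}
2d(b,b')^2&\le\varphi_w(b')-\varphi_w(b)+\varphi_{w'}(b)-\varphi_{w'}(b')\\
&\le2\,d(b,b')\,m_s\,d(w_s,w'_s).
\end{align*}

For (iii), the points $(w_s,\psi(w_s))$ lie in the epigraph of $\psi$, which is closed and convex in $X\times\mathbb R$. Their mean squared distance from $(x,t)$ is $\varphi_w(x)+m_s(\psi(w_s)-t)^2$. Its unique minimizer is $(b(w),m_s\psi(w_s))$. Projecting onto the epigraph does not increase this function, so the minimizer belongs to the epigraph.
\end{proof}

\begin{definition}
A bounded Lipschitz action of $S$ on $X$ is a family $(T_s)_{s\in S}$ of Lipschitz self-mappings of $X$ such that $T_{us}=T_uT_s$ for all $u,s\in S$, and $\bigcup_sT_s(B)$ is bounded for every bounded $B\subset X$. We write $k_s=\Lip(T_s)$, and $\Fix(S)$ denotes the set of common fixed points.
\end{definition}

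The boundedness condition holds if $X$ is bounded. It also holds if $\sup_sk_s<\infty$ and one orbit is bounded.

\begin{thm}\label{thm:hadamard}
Let $(T_s)$ be a bounded Lipschitz action of $S$ on a Hadamard space $X$, and let $m$ be a left invariant mean on $S$. Suppose that $1\le\kappa<\pi/2$ and
\begin{equation}\label{eq:hyp}
m_s\min\{k_s^2,M\}\le\kappa^2\qquad\text{for all }M>0 .
\end{equation}
Then $\Fix(S)\ne\emptyset$. More precisely, put
\[
\lambda=\frac{\cos\kappa}{1+\kappa},\qquad\theta=(1-\lambda\cos\kappa)^{1/2},\qquad
Gz=b\big(((1-\lambda)z\oplus\lambda T_sz)_{s\in S}\big).
\]
The iterates $G^n$ converge to a retraction $P$ of $X$ onto $\Fix(S)$ which is H\"older continuous on bounded sets, and
\begin{equation}\label{eq:rate}
d(G^nx,Px)\le\frac{\theta^n}{1-\theta}\,\sup_sd(x,T_sx)\qquad(x\in X,\ n\ge0).
\end{equation}
\end{thm}

Condition \eqref{eq:hyp} holds in particular if $k_s\le\kappa$ for all $s$. For a single mapping the theorem gives the following. In Hilbert spaces, it replaces the constant $2$ of \cite{Gor} by $\pi^2/4$.

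\begin{cor}\label{cor:cesaro}
Let $T$ be a Lipschitz self-mapping of a bounded Hadamard space $X$ with
\[
\liminf_{N\to\infty}\frac1N\sum_{n=1}^N\Lip(T^n)^2<\frac{\pi^2}4 .
\]
Then the fixed point set of $T$ is a nonempty H\"older retract of $X$.
\end{cor}

\begin{proof}
Choose $N_i\to\infty$ realizing the lower limit, and let $m(f)$ be the limit of $N_i^{-1}\sum_{n\le N_i}f(n)$ along a free ultrafilter. This is an invariant mean on $(\mathbb N,+)$, and the action $T_n=T^n$ satisfies \eqref{eq:hyp} for some $\kappa\in[1,\pi/2)$.
\end{proof}

We now assume the hypotheses of Theorem \ref{thm:hadamard}. Condition \eqref{eq:hyp} will be used in the form
\begin{equation}\label{eq:use}
f\in\ell_\infty(S),\quad c\ge0,\quad f(s)\le c\,k_s^2\ \text{ for all }s\quad\Longrightarrow\quad m(f)\le c\,\kappa^2 .
\end{equation}

Let $\mathcal B(X)$ be the space of real functions on $X$ which are bounded on bounded sets. Let $\mathcal M$ be the set of linear functionals $\mu$ on $\mathcal B(X)$ with these two properties:
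\begin{itemize}
\item there is a nonempty bounded set $B\subset X$ such that $\mu(f)\le\sup_Bf$ for all $f$;
\item $\mu(f\circ T_s)=\mu(f)$ for all $f$ and all $s\in S$.
\end{itemize}
Every $\mu\in\mathcal M$ is positive with $\mu(1)=1$, and so satisfies Minkowski's inequality. By left invariance of $m$, the functional $f\mapsto m_sf(T_sx)$ belongs to $\mathcal M$ for each $x\in X$. The elements of $\mathcal M$ replace the long orbit segments of Section 2. Define
\[
\rho(z)=\inf_{\mu\in\mathcal M}\big(\mu_y\,d(z,y)^2\big)^{1/2}.
\]

\begin{lem}\label{lem:rho2}
The function $\rho$ is $1$-Lipschitz, and for $z\in X$ and $u\in S$,
\[
\frac{d(z,T_uz)}{1+k_u}\le\rho(z)\le\sup_sd(z,T_sz).
\]
In particular, $\rho(z)=0$ if and only if $z\in\Fix(S)$.
\end{lem}

\begin{proof}
The first assertion follows from Minkowski's inequality. The upper bound is obtained from the functional $f\mapsto m_sf(T_sz)$. For the lower bound, take quadratic means with respect to $\mu\in\mathcal M$ in $d(z,T_uz)\le d(z,T_uy)+k_ud(y,z)$, and use the invariance of $\mu$.
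\end{proof}

Next we describe the space in which our curves will lie. Fix $z\in X$ and $\mu\in\mathcal M$. Let $\mathcal X$ be the set of mappings $F\colon S\times X\to X$ such that $F(S\times B)$ is bounded whenever $B$ is bounded. The formula
\[
D(F,F')=\big(m_s\,\mu_y\,d(F(s,y),F'(s,y))^2\big)^{1/2}
\]
defines a pseudometric on $\mathcal X$. The two means are always applied in this order. Write $|F|$ for the $D$-distance from $F$ to the constant mapping $z$. For $t\in[0,1]$ put
\[
(tF)(s,y)=(1-t)z\oplus tF(s,y),\qquad
[F,F']=\tfrac12\big(|F|^2+|F'|^2-D(F,F')^2\big).
\]
Then $|tF|=t|F|$, $D(tF,F)=(1-t)|F|$ and $t(t'F)=(tt')F$. Averaging \eqref{eq:CN} gives
\[
D(tF,F')^2\le(1-t)|F'|^2+tD(F,F')^2-t(1-t)|F|^2 ,
\]
which can be rewritten as
\begin{equation}\label{eq:hom}
[tF,F']\ge t\,[F,F'].
\end{equation}
This inequality is enough for an analogue of Lemma \ref{lem:curve}.

\begin{lem}\label{lem:curve2}
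Let $(\Gamma_t)_{0\le t\le1}$ be an $L$-Lipschitz curve in $\mathcal X$ with $|\Gamma_t|\ge r>0$ for all $t$, where $L<\pi r$. Put $\widehat\Gamma_t=(r/|\Gamma_t|)\Gamma_t$. Then
\[
[\widehat\Gamma_0,\widehat\Gamma_1]\ge r^2\cos(L/r).
\]
\end{lem}

\begin{proof}
Let $a=|\Gamma_t|$ and $a'=|\Gamma_{t'}|$. Applying \eqref{eq:hom} in each variable, we get
\[
D(\widehat\Gamma_t,\widehat\Gamma_{t'})^2=2r^2-2[\widehat\Gamma_t,\widehat\Gamma_{t'}]
\le\frac{r^2}{aa'}\big(2aa'-2[\Gamma_t,\Gamma_{t'}]\big)\le D(\Gamma_t,\Gamma_{t'})^2 .
\]
So $(\widehat\Gamma_t)$ is an $L$-Lipschitz curve in the sphere $\Sigma=\{F:|F|=r\}$.

For $F,F'\in\Sigma$ and $\alpha\in[0,\pi]$, say that $F$ and $F'$ are $\alpha$-close if $D(F,F')\le2r\sin(\alpha/2)$. This is equivalent to $[F,F']\ge r^2\cos\alpha$. We claim that if $\alpha\le\pi/2$ and both $F_1$ and $F_2$ are $\alpha$-close to $F$, then $F_1$ and $F_2$ are $2\alpha$-close. Indeed, with $c=\cos\alpha\in[0,1]$, inequality \eqref{eq:hom} gives
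\[
D(F_i,cF)^2=r^2+c^2r^2-2[F_i,cF]\le r^2-c^2r^2=r^2\sin^2\alpha ,
\]
and hence $D(F_1,F_2)\le2r\sin\alpha$.

Now let $\alpha_n=2\arcsin(2^{-n-1}L/r)$. Then $2^n\alpha_n\to L/r$, so $2^n\alpha_n\le\pi$ for large $n$. Consecutive points among the $\widehat\Gamma_{j2^{-n}}$, $0\le j\le2^n$, are $\alpha_n$-close. Using the claim $n$ times, we find that $\widehat\Gamma_0$ and $\widehat\Gamma_1$ are $2^n\alpha_n$-close. Let $n\to\infty$.
\end{proof}

\begin{pro}\label{pro:step2}
For every $z\in X$ we have $d(z,Gz)\le\rho(z)$ and $\rho(Gz)\le\theta\rho(z)$.
\end{pro}

\begin{proof}
Put $r=\rho(z)$. If $r=0$, then $z\in\Fix(S)$ and $Gz=z$. So assume $r>0$. Choose $\mu\in\mathcal M$ such that $R=(\mu_y\,d(z,y)^2)^{1/2}$ satisfies $\kappa R<\pi r/2$. Note that $R\ge r$, and that $R$ can be taken arbitrarily close to $r$. In the corresponding space $\mathcal X$ consider the curve
\[
\Gamma_t(s,y)=T_s\big((1-t)z\oplus ty\big),\qquad0\le t\le1 .
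\]
We have $\mu_y\,d(\Gamma_t(s,y),\Gamma_{t'}(s,y))^2\le k_s^2|t-t'|^2R^2$ for every $s$. By \eqref{eq:use}, the curve is $\kappa R$-Lipschitz.

For each $t$, the functional $\nu_t(f)=m_s\mu_yf(\Gamma_t(s,y))$ belongs to $\mathcal M$. Indeed, the first property follows from the boundedness of the action. The second follows from $T_u\Gamma_t(s,y)=\Gamma_t(us,y)$ and the left invariance of $m$. By the definition of $\rho$, therefore, $|\Gamma_t|\ge r$ for all $t$. Lemma \ref{lem:curve2} now gives
\begin{equation}\label{eq:angle}
[\widehat\Gamma_0,\widehat\Gamma_1]\ge r^2\cos(\kappa R/r).
\end{equation}

By the invariance of $\mu$ we have $|\Gamma_1|=R$. The number $a=|\Gamma_0|=(m_s\,d(z,T_sz)^2)^{1/2}$ satisfies $r\le a\le R+\kappa R$. Since $a$ does not depend on $\mu$, we get $r\le a\le(1+\kappa)r$. Thus $\sigma=\lambda a$ satisfies
\begin{equation}\label{eq:sigma}
\lambda r\le\sigma\le r\cos\kappa .
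\end{equation}
Let $w_s=(1-\lambda)z\oplus\lambda T_sz$, so that $Gz=b(w)$. Lemma \ref{lem:bar}(i) gives $d(z,Gz)^2\le\varphi_w(z)=\sigma^2\le r^2$, which is the first assertion.

For the second, let $W=\lambda\Gamma_0=(\sigma/r)\widehat\Gamma_0$. Then $W(s,y)=w_s$ and $|W|=\sigma$. By \eqref{eq:hom} and \eqref{eq:angle}, $[W,\widehat\Gamma_1]\ge\sigma r\cos(\kappa R/r)$. Since $D(\widehat\Gamma_1,\Gamma_1)=R-r$, it follows that
\[
D(W,\Gamma_1)\le\big(\sigma^2+r^2-2\sigma r\cos(\kappa R/r)\big)^{1/2}+R-r .
\]
The function $\psi(x)=\mu_y\,d(x,y)^2$ is continuous, convex and bounded on bounded sets. By Lemma \ref{lem:bar}(iii) and the invariance of $\mu$,
\[
\rho(Gz)^2\le\psi(Gz)\le m_s\mu_y\,d(w_s,y)^2=m_s\mu_y\,d(w_s,T_sy)^2=D(W,\Gamma_1)^2 .
\]
Now vary $\mu$ so that $R\to r$. Using \eqref{eq:sigma}, we obtain
\[
\rho(Gz)^2\le r^2-2\sigma r\cos\kappa+\sigma^2\le r^2-\sigma r\cos\kappa\le(1-\lambda\cos\kappa)r^2 .\qedhere
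\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hadamard}]
By Proposition \ref{pro:step2},
\[
d(G^nx,G^{n+1}x)\le\rho(G^nx)\le\theta^n\rho(x).
\]
As $0<\theta<1$, the sequence $(G^nx)$ converges to a point $Px$. Lemma \ref{lem:rho2} shows that $Px\in\Fix(S)$ and that \eqref{eq:rate} holds. Since $G$ fixes every point of $\Fix(S)$, so does $P$.

It remains to prove H\"older continuity. By Lemma \ref{lem:bar}(ii), \eqref{eq:convex}, the Cauchy--Schwarz inequality and \eqref{eq:use},
\[
d(Gx,Gx')\le(1-\lambda)d(x,x')+\lambda\,m_s\,d(T_sx,T_sx')\le\kappa\,d(x,x')\le2\,d(x,x').
\]
Let $B$ be bounded. By \eqref{eq:rate} there is $c$ such that $d(G^nx,Px)\le c\theta^n$ for all $x\in B$ and $n\ge0$. In particular $P(B)$ is bounded, so it suffices to consider $x,x'\in B$ with $0<\delta=d(x,x')\le1$. Choose $n\ge0$ with $(\theta/2)^{n+1}<\delta\le(\theta/2)^n$, and define $\alpha\in(0,1)$ by $(\theta/2)^\alpha=\theta$. Then
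\[
d(Px,Px')\le2c\theta^n+2^n\delta\le(2c+1)\theta^n\le\frac{2c+1}{\theta}\,\delta^\alpha .\qedhere
\]
\end{proof}

\begin{rem}
In a Hilbert space, $b(w)$ is the weak mean of $w$, given by $\langle b(w),h\rangle=m_s\langle w_s,h\rangle$. So for a single mapping, $Gz$ is a fixed convex combination of $z$ and a weak Banach limit of the orbit of $z$. The iteration uses only weak limits, but it converges in norm. For $\kappa<\sqrt2$, H\"older retractions for uniformly Lipschitz amenable semigroups in Hilbert spaces were obtained by Wi\'snicki \cite{Wis}.
\end{rem}

\section{The case $k\ge\pi/2$ and approximate fixed points}

The following example is due to Baillon \cite{Bai}; see also \cite[Chapter 16]{GK}. We include the short verification.

\begin{example}\label{ex:baillon}
The closed unit ball $B_H$ of an infinite-dimensional Hilbert space $H$ admits a uniformly $\pi/2$-Lipschitz self-mapping without fixed points.
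\end{example}

\begin{proof}
Identify $H$ with $\ell_2(\mathbb N;H)$. Let $U$ be the right shift, and let $e$ be a unit vector orthogonal to its range. Put $T0=e$ and
\[
Tx=\cos\Big(\frac\pi2\|x\|\Big)\,e+\sin\Big(\frac\pi2\|x\|\Big)\frac{Ux}{\|x\|},\qquad0<\|x\|\le1 .
\]
Then $T$ takes values in the unit sphere, on which it agrees with $U$. So $T$ has no fixed point, and $T^n=U^{n-1}T$. Given $x,y\in B_H$, let $\alpha=\frac\pi2\|x\|$ and $\beta=\frac\pi2\|y\|$, and let $\phi$ be the angle between $x$ and $y$ (arbitrary if one of them is zero). Then
\begin{align*}
\|Tx-Ty\|^2&=2\big(1-\cos(\alpha-\beta)\big)+2\sin\alpha\sin\beta\,(1-\cos\phi)\\
&\le(\alpha-\beta)^2+2\alpha\beta(1-\cos\phi)=\frac{\pi^2}4\|x-y\|^2 .\qedhere
\end{align*}
\end{proof}

Together with Theorem \ref{thm:hilbert}, this determines the threshold, including the behavior at the endpoint. It also shows that the constants in Theorem \ref{thm:hadamard} and Corollary \ref{cor:cesaro} cannot be improved.

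\begin{cor}\label{cor:exact}
Let $H$ be an infinite-dimensional Hilbert space and $k\ge0$. The following are equivalent.
\begin{itemize}
\item[(1)] Every uniformly $k$-Lipschitz self-mapping of a nonempty bounded closed convex subset of $H$ has a fixed point.
\item[(2)] Every uniformly $k$-Lipschitz self-mapping of $B_H$ has a fixed point.
\item[(3)] $k<\pi/2$.
\end{itemize}
\end{cor}

The next example explains the number $\sqrt2$. To pass it one has to use more of the convex set than the orbits and their centers. Our proofs use the segments between them.

\begin{example}
Let $(e_n)$ be the unit vector basis of $\ell_2$ and $K=\{0,e_1,e_2,\dots\}$. Define $T\colon K\to K$ by $T0=e_1$ and $Te_n=e_{n+1}$. Then $K$ is weakly compact and contains the asymptotic center of every orbit, while $T$ is uniformly $\sqrt2$-Lipschitz and has no fixed point.
\end{example}

\begin{proof}
Every orbit is a tail of $(e_n)$, whose asymptotic center in $\ell_2$ is $0$. Distinct points of $K$ are at distance $1$ or $\sqrt2$, so every self-mapping of $K$ is $\sqrt2$-Lipschitz.
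\end{proof}

We return to approximate fixed points. On a bounded closed convex subset of a Hilbert space, every continuous self-mapping has a sequence with $x_n-Tx_n\to0$ weakly \cite{BKL,Kal}. The mapping of Example \ref{ex:baillon} even has such a sequence for the norm, namely $x_n=n^{-1/2}(e+Ue+\dots+U^{n-1}e)$.

For large $k$, approximation in norm fails. By Benyamini and Sternfeld \cite{BS}, there is an $L$-Lipschitz retraction $Q$ of $B_H$ onto the unit sphere, for some $L$. The iterates of $T=-Q$ are $\pm Q$, so $T$ is uniformly $L$-Lipschitz, and $2=\|Qx-QTx\|\le L\|x-Tx\|$ for all $x\in B_H$. Thus there is a finite threshold for the existence of approximate fixed points in norm, and Theorem \ref{thm:hilbert} shows that it is at least $\pi/2$. Our methods leave the following questions open.

\begin{problems}\leavevmode
\begin{itemize}
\item Is there, for every $k>\pi/2$, a uniformly $k$-Lipschitz mapping $T\colon B_{\ell_2}\to B_{\ell_2}$ with $\inf_x\|x-Tx\|>0$?
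\item What is the exact fixed point threshold in $\ell_p$ and $L_p$ for $1<p<\infty$, $p\neq2$?
\item Does the constant $\pi/2$ remain valid for left reversible semigroups, and in particular for non-amenable groups?
\end{itemize}
\end{problems}

In the last question the constant $\sqrt2$ is known to work in Hilbert spaces \cite{DR,IT}. Our proof needs an invariant mean in order to keep the whole curve $(\Gamma_t)$ outside a single ball.

\end{document}
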